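\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\overline{\mathbb D}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\sg}{\sigma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Conformal dimension of transcendental Julia sets]{Conformal Dimension of Julia Sets and Escaping Sets of Entire Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
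\subjclass[2020]{Primary 37F10, 30L10; Secondary 30D05, 37F35}
\keywords{Transcendental dynamics, conformal dimension, quasisymmetric maps, escaping set}

\begin{abstract}
Let $f$ be a transcendental entire function such that $\log\log M(r,f)\le(\log r)^{q+o(1)}$ for some $q\ge1$. We prove that the escaping set of $f$ has conformal dimension at least $1+1/q$, and that so does the Julia set unless $f$ has a multiply connected Fatou component. For functions of finite order the conformal dimension is therefore two: no quasisymmetric map, into any metric space, lowers the Hausdorff dimension.

The bound is attained for every $q$. As a consequence, for each $d\in(1,2]$ there is a Julia set of dimension $d$ that is minimal for conformal dimension. We also show that the conformal packing dimension of the same sets equals two, whatever the growth of $f$.
\end{abstract}

\maketitle

\section{Introduction}

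The conformal dimension $\Cdim_H X$ of a metric space $X$ is the infimum of the Hausdorff dimensions of its quasisymmetric images. It goes back to Pansu \cite{Pa} and has become a basic invariant of boundaries of hyperbolic groups and of expanding dynamical systems; the book \cite{MT} describes the theory. For hyperbolic rational maps, Ha\"issinsky and Pilgrim \cite{HP} used its Ahlfors regular version to tell homeomorphic Julia sets apart. A space with $\Cdim_HX=\dim_HX$ is called \emph{minimal}. The model examples are products with an interval \cite{Ty,BT}. Further ones are certain Cantor sets \cite{BT,Hak} and the graph of Brownian motion \cite{BHL}.

\medskip\noindent
For a transcendental entire function $f$, it is the ordinary dimensions of the Julia set $J(f)$ and of the escaping set $I(f)$ that have been studied. McMullen \cite{McM} showed that both sets have Hausdorff dimension two when $f(z)=\lambda e^z$. Bara\'nski \cite{Ba} and Schubert \cite{Sch} extended this to the functions of finite order in the class $\mathcal B$ of functions with a bounded singular set. The same conclusion was obtained by Bergweiler and Karpi\'nska \cite{BK} for regularly growing functions, and recently by Cui \cite{Cu} for functions of finite order that are bounded on a curve tending to infinity. In infinite order the relevant quantity is
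\begin{equation}\label{eq:q}
q(f)=\max\Big\{1,\ \limsup_{r\to\infty}\frac{\log\log\log M(r,f)}{\log\log r}\Big\},
\end{equation}
where $M(r,f)$ is the maximum modulus. Bergweiler, Karpi\'nska and Stallard \cite{BKS} proved that $\dim_HI(f)\ge1+1/q(f)$ for $f\in\mathcal B$, and equality holds for examples of Stallard \cite{St}. The packing dimension of $J(f)$ equals two in the class $\mathcal B$ by a theorem of Rippon and Stallard \cite{RS1}, which Bergweiler \cite{Be} carried over to a much larger class.

\medskip\noindent
It is natural to ask how much of this dimension survives a quasisymmetric change of the metric. Quasiconformal maps of the plane preserve the value two \cite{GV}, but they do not preserve smaller values, a difficulty pointed out at the end of \cite{BKS}. For maps into general metric spaces the results above give no information, even for $\lambda e^z$. Their proofs distribute mass on a Cantor set, and this alone is no obstruction: totally disconnected self-similar sets with separated pieces can have any dimension in $(0,2)$, and they all have conformal dimension zero. Nor is there an evident product structure. For $\lambda e^z$ with $0<\lambda<1/e$ the Julia set is a union of curves, but once their endpoints are removed this union has dimension one \cite{Ka}. To our knowledge, no lower bound beyond the topological bound $1$ has been established for the conformal dimension of the Julia set of any transcendental entire function with non-empty Fatou set.

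\medskip\noindent
The main result of this paper (Theorem~\ref{thm:main}) is that
\begin{equation}\label{eq:main}
\Cdim_H I(f)\ \ge\ 1+\frac1{q(f)}
\end{equation}
for every transcendental entire function with $q(f)<\infty$. The same bound holds for $J(f)$ if $f$ has no multiply connected Fatou component. Nothing is assumed about the singular values or the regularity of growth. In finite order the conformal dimension is thus equal to two (Corollary~\ref{cor:finite}). For Stallard's functions we obtain the exact value as well, so that every $d\in(1,2]$ is the dimension of a minimal Julia set (Corollary~\ref{cor:minimal}). Finally, we prove without any growth condition that the conformal packing dimension of these sets is two (Theorem~\ref{thm:packing}). The lower bounds for $\dim_H$ and $\dim_P$ recalled above correspond to the identity map.

\medskip\noindent
The proof replaces curves by chains of discs of two kinds, which alternate from one scale to the next. Chains of the first kind follow a path along which $|f|$ increases. There is only one of them at a time, and its length is governed by $q(f)$. Chains of the second kind follow level curves of $|f|$. There are about $N$ of them, each with at most a constant times $N$ discs, so that they behave like the rows of an $N\times N$ grid. A grid gains a factor $N^{2-p}$ in $p$-dimensional content, a single chain of $k$ discs loses a factor $k^{p-1}$, and the balance gives \eqref{eq:main}.

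Several ingredients are adapted from earlier work. The length--area obstruction to lowering dimension is due to Pansu and Tyson \cite{Pa,Ty}, and Hakobyan \cite{Hak} extended it to disconnected sets. Nested families of inverse branches were used by McMullen \cite{McM}, and radii of regular growth are selected along orbits in \cite{BKS} and \cite{Cu}. Our path of successive maxima is in the spirit of Lewis, Rossi and Weitsman \cite{LRW}. The count of obstructions in Section~\ref{sec:levels} is a length--area argument of the kind used in Ahlfors' theory of covering surfaces \cite{Ah}.

\medskip\noindent
Section~\ref{sec:prelim} collects the classical facts we need. Section~\ref{sec:systems} contains a criterion for conformal dimension in which no function theory appears. The two kinds of chains are produced in Sections~\ref{sec:levels} and~\ref{sec:growth}, and they are put together in Section~\ref{sec:main}.

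\section{Preliminaries and Distortion Properties}\label{sec:prelim}

\subsection{Dynamical preliminaries}
Throughout, $f$ is a transcendental entire function and $M(r)=M(r,f)$. The escaping set is $I(f)=\{z:f^n(z)\to\infty\}$. Let $R>0$ be such that $M(r)>r$ for $r\ge R$. The \emph{fast escaping set} is
\[
A(f)=\{z:\text{ there is }l\ge0\text{ with }|f^{n+l}(z)|\ge M^n(R)\text{ for all }n\ge1\},
\]
where $M^n$ is the $n$-th iterate of $M$. It is contained in $I(f)$ and does not depend on $R$; see \cite{RS2}. If $f\in\mathcal B$, then $I(f)\subset J(f)$ by \cite{EL}. Functions of finite order have $q(f)=1$.

\subsection{Discs and quasisymmetric maps}
We write $\D(z,r)$ and $\cD(z,r)$ for open and closed Euclidean discs. The radius of a disc $D$ is $r(D)$, and $tD$ is the concentric disc of radius $tr(D)$. If $D'\subset D$ and $t\ge1$, then $tD'\subset tD$. We use Vitali's lemma in the following form: a finite family of closed discs has a pairwise disjoint subfamily such that each disc of the family lies in $3D$ for some $D$ of the subfamily.

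Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $\phi$ from $X\subset\C$ onto a metric space with metric $\mathrm d$ is \emph{$\eta$-quasisymmetric} if
\[
|z-y|\le t|z-y'|\quad\Longrightarrow\quad \mathrm d(\phi(z),\phi(y))\le\eta(t)\,\mathrm d(\phi(z),\phi(y')).
\]
For bounded sets $U\subset V\subset X$ with $\diam U>0$ we then have, by \cite[Proposition 10.8]{He},
\begin{equation}\label{eq:qs}
\diam\phi(V)\le2\eta\Big(\frac{\diam V}{\diam U}\Big)\diam\phi(U).
\end{equation}
The packing dimension $\dim_PZ$ is the infimum of those $s$ for which $Z$ is a countable union of sets of upper box dimension less than $s$. We put
\[
\Cdim_HX=\inf_\phi\dim_H\phi(X),\qquad \Cdim_PX=\inf_\phi\dim_P\phi(X),
\]
where $\phi$ runs over all quasisymmetric maps defined on $X$. Both quantities are monotone in $X$. Our lower bounds come from compact subsets of $\C$, so they hold equally for the spherical metric.

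\subsection{Two classical estimates}
Given distinct points $a,b\in\C$ and $t>0$, put
\[
\Om_t=\Om_t(a,b)=\{\zeta:\dist(\zeta,[a,b])<t|a-b|\}.
\]

\begin{lem}[Jensen]\label{lem:jensen}
There is an absolute constant $C$ with the following property. If $h\not\equiv0$ is holomorphic in $\Om_{1/5}$ and $|h|\le e^T\max_{[a,b]}|h|$ there, then $h$ has at most $CT$ zeros in $\Om_{1/6}$.
\end{lem}

\begin{proof}
Consider the Green function of $\Om_{1/5}$ with pole at a point where $\max_{[a,b]}|h|$ is attained. By the Poisson--Jensen formula, its values at the zeros of $h$ have sum at most $T$. On $\Om_{1/6}$ it is bounded below by a positive absolute constant.
\end{proof}

\begin{lem}[Milloux--Schmidt inequality, {\cite[\S6.1]{Hay}}]\label{lem:MS}
Let $v$ be subharmonic in $\D(z_0,R)$, with $v\le T$ for some $T>0$. If $\inf_{|z-z_0|=t}v(z)\le0$ for every $t\in(0,R)$, then
\[
v(z)\le\frac{4T}\pi\arctan\sqrt{|z-z_0|/R},\qquad z\in\D(z_0,R).
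\]
\end{lem}

\section{Systems of Chains and Their Conformal Dimension}\label{sec:systems}

All discs in this section are closed, and $\La\ge10$ is a constant.

\begin{dfn}[\emph{Chain}]
A \emph{chain in a disc $D$} is a finite sequence of discs $D_1,\dots,D_k\subset\frac12D$ such that
\[
\La D_j\cap\La D_{j+1}\ne\emptyset\quad(1\le j<k)\qquad\text{and}\qquad\diam\bigcup_{j=1}^k\La D_j\ge\frac{r(D)}\La.
\]
\end{dfn}

\begin{dfn}[\emph{System}]
A \emph{$(\La,N_0)$-system} is a rooted tree whose vertices are discs. Those of even generation, the root included, are called \emph{cells}, and the others are called \emph{blocks}. Each block $D$ carries a number $N(D)$, and the following holds.
\begin{itemize}
\item[(S1)] The children of a cell $Q$ form one chain $D_1,\dots,D_{k(Q)}$ in $Q$, and $N(D_j)\ge2^jN_0$.
\item[(S2)] The children of a block $D$ are divided into at least $N(D)/\La$ chains in $D$, each with at most $\La N(D)$ members. The radii of consecutive members of such a chain have ratio between $1/\La$ and $\La$. The discs $3Q$, where $Q$ runs over all children of $D$, are pairwise disjoint.
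\end{itemize}
The system has \emph{exponent} $\alpha\ge0$ if, in addition, each cell $Q$ carries a number $x(Q)\ge1$ such that
\begin{itemize}
\item[(S3)] $k(Q)\le x(Q)^\alpha$, and $x(Q')\le\La N(D)x(Q)$ whenever $D$ is a child of $Q$ and $Q'$ is a child of $D$.
\end{itemize}
\end{dfn}

The discs of an infinite branch shrink to a point. The set $X$ of all these points is the \emph{limit set} of the system. It is compact and meets every vertex.

\begin{thm}\label{thm:criterion}
Let $\La$ and $\eta$ be given, and let $1<p<2$ and $\alpha\ge0$ satisfy $\alpha(p-1)<2-p$. There is $N_*$ such that the following holds for every $(\La,N_0)$-system with $N_0\ge N_*$ and every $\eta$-quasisymmetric map $\phi$ on its limit set $X$.
\begin{enumerate}
\item $\dim_P\phi(X)\ge p$.
\item If the system has exponent $\alpha$, then $\phi(X)$ has positive $p$-dimensional Hausdorff measure.
\end{enumerate}
\end{thm}

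The proof occupies the next three subsections. In them $N_0>64\La^5$, and $C$ denotes constants that depend only on $\La$, $\eta$ and $p$.

\subsection{Weights of discs}
Put $\lambda=16\La^3$ and call a disc $D$ \emph{thick} if $\diam(X\cap D)\ge r(D)/\lambda$.

\begin{lem}\label{lem:thick}
Every vertex is thick. In particular, $X$ has no isolated points.
\end{lem}

\begin{proof}
Call a child of a vertex $D$ small if its radius is less than $r(D)/(8\La^2)$. Suppose that one of the chains $(D_j)$ of children of $D$ has only small members. Each point of $\bigcup\La D_j$ is then within $r(D)/(4\La)$ of $X\cap D$, and so
\begin{equation}\label{eq:thick}
\diam(X\cap D)\ge r(D)/(2\La).
\end{equation}
The children of a block $D$ are disjoint, so at most $64\La^4<N(D)/\La$ of them fail to be small. Hence \eqref{eq:thick} holds for all blocks. A cell either satisfies \eqref{eq:thick} or has a child that is not small. In the second case we apply \eqref{eq:thick} to that child.
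\end{proof}

The \emph{weight} of a disc is $w(D)=\diam\phi(X\cap D)$. By \eqref{eq:qs}, a thick disc $E$ satisfies
\begin{equation}\label{eq:doubling}
w(E)>0\qquad\text{and}\qquad w(tE)\le2\eta(2t\lambda)\,w(E)\quad(t\ge1).
\end{equation}

\begin{lem}\label{lem:length}
Let $(D_j)$ be a chain in $D$. Let $\mathcal E$ be a finite family of thick discs such that the discs $\lambda E$, $E\in\mathcal E$, cover $\Gamma=\bigcup\La D_j$. Then
\[
w(D)\le C\sum_{E\in\mathcal E}w(E).
\]
\end{lem}

\begin{proof}
The set $\Gamma$ is connected and lies in $\La D$. We may assume that every $\lambda E$ meets it. If $r(E)\ge r(D)/(8\lambda\La)$ for some $E$, then $D\subset CE$, and \eqref{eq:doubling} gives the claim.

Otherwise choose points $y_E\in X\cap E$ and let $Y$ be the set of these points. Then $Y\subset2\La D$ and $\diam Y\ge r(D)/(2\La)$. By \eqref{eq:qs},
\[
w(D)\le w(2\La D)\le C\diam\phi(Y).
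\]
If $\lambda E$ meets $\lambda E'$ and $r(E')\le r(E)$, then $y_E,y_{E'}\in3\lambda E$, and so $\mathrm d(\phi(y_E),\phi(y_{E'}))\le Cw(E)$. Since $\Gamma$ is connected, any two of the discs $\lambda E$ are joined by a sequence of distinct such discs in which neighbours intersect. Therefore $\diam\phi(Y)\le C\sum w(E)$.
\end{proof}

\subsection{Choosing a child of low density}
A \emph{load} is a countable family of sets $E_i$ with masses $m_i>0$, $\sum m_i<\infty$, of one of two types. In a \emph{disc load} each $E_i$ is a thick disc and $m_i=w(E_i)^p$. In a \emph{point load} each $E_i$ is a single point, with $r(E_i)=0$, and the masses are arbitrary. Given a load and a vertex $D$, put
\[
S(D)=\sum_{E_i\cap D\ne\emptyset}m_i,\qquad\Theta(D)=\frac{S(D)}{w(D)^p}.
\]
We say that $E_i$ \emph{hides} $D$ if it meets $D$ and $r(E_i)\ge r(D)$. In this case $D\subset3E_i$. A vertex that is not hidden is \emph{visible}. Every $E_i$ that meets a visible vertex $D$ lies in $3D$. For a point load all vertices are visible.

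In the next two lemmas, $\e>0$ and $C_*\ge1$ are suitable constants depending only on $\La$, $\eta$ and $p$.

\begin{lem}\label{lem:A}
Let $Q$ be a cell with children $D_1,\dots,D_k$. In the case of a disc load assume that $k^{p-1}\Theta(Q)\le\e$. Then there is $j$ such that
\[
\Theta(D_j)\le C_*\min\{k,j^2\}^{p-1}\,\Theta(Q).
\]
\end{lem}

\begin{proof}
For each hidden child choose a disc that hides it. This gives at most $k$ members of the load, all of which meet $Q$. By H\"older's inequality their weights have sum at most
\[
k^{1-1/p}S(Q)^{1/p}\le\e^{1/p}w(Q).
\]
(For a point load there are no such discs.) By Vitali's lemma there is a set $V$ of indices of visible children such that the discs $\La D_j$, $j\in V$, are disjoint, while the discs $3\La D_j$, $j\in V$, cover $\La D_l$ for every visible $D_l$. Apply Lemma~\ref{lem:length} to the chosen hiding discs together with the $D_j$, $j\in V$. For small $\e$ the contribution of the former is absorbed, and
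\[
w(Q)\le C\sum_{j\in V}w(D_j).
\]
Put $t_j=\min\{k,j^2\}$. Since $\sum_{j\le k}1/t_j\le3$, H\"older's inequality gives
\[
w(Q)^p\le C\sum_{j\in V}t_j^{p-1}w(D_j)^p.
\]
No $E_i$ meets two of the discs $D_j$, $j\in V$, so $\sum_{j\in V}S(D_j)\le S(Q)$. Comparing the two sums we find $j\in V$ with $\Theta(D_j)\le Ct_j^{p-1}\Theta(Q)$.
\end{proof}

\begin{lem}\label{lem:B}
Let $D$ be a block and $N=N(D)$. In the case of a disc load assume that $\Theta(D)\le\e$. Then $D$ has a child $Q$ with
\[
\Theta(Q)\le C_*N^{p-2}\,\Theta(D).
\]
\end{lem}

\begin{proof}
Let $n\ge N/\La$ be the number of chains in (S2). We shall show that at least $n/2$ of these chains $\mathcal C$ satisfy
\begin{equation}\label{eq:visible}
w(D)\le C\sum_{Q\in\mathcal C\text{ visible}}w(Q).
\end{equation}
Granting this, we apply H\"older's inequality to each such chain and add up. The result is
\[
N^{2-p}w(D)^p\le C\sum w(Q)^p,
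\]
where the sum is over the visible children of $D$. The discs $3Q$ are disjoint, so the corresponding sum of the $S(Q)$ is at most $S(D)$. The lemma follows.

For a point load, \eqref{eq:visible} holds for all chains by Lemma~\ref{lem:length}. Consider a disc load, put $\kappa=2\La^2$, and let $\mathcal E$ be the family of those $E_i$ that meet $D$. If $\e$ is small, then
\begin{equation}\label{eq:smallE}
r(E)\le r(D)/\kappa\qquad(E\in\mathcal E).
\end{equation}
Indeed, otherwise $D\subset(1+2\kappa)E$, and \eqref{eq:doubling} gives $\Theta(D)\ge1/C$.

\medskip\noindent
\emph{Claim.} If $E\in\mathcal E$ hides a member of a chain $\mathcal C$, then the radii of the members of $\mathcal C$ contained in $\kappa E$ have sum at least $r(E)$.

\medskip
Suppose not. The hidden member lies in $3E$. Take the longest run of consecutive members of $\mathcal C$ that includes it and lies in $\kappa E$. The radii in this run have sum less than $r(E)$, so all its centres are within $(2+2\La)r(E)$ of the centre of $E$. A member of $\mathcal C$ adjacent to the run would have radius at most $\La r(E)$, and its centre would be within $\La(1+\La)r(E)$ of one of these centres. It would thus lie in $(\La^2+4\La+2)E\subset\kappa E$, contrary to maximality. So the run is all of $\mathcal C$. But then
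\[
\diam\bigcup_{Q\in\mathcal C}\La Q<2\La r(E)\le r(D)/\La
\]
by \eqref{eq:smallE}, which is impossible for a chain. This proves the claim.

\medskip
For a child $Q$ of $D$ define
\[
\rho(Q)=r(Q)\sup\Big\{\frac{w(E)}{r(E)}:E\in\mathcal E,\ Q\subset\kappa E\Big\},
\]
with $\sup\emptyset=0$. Since the children are disjoint and $p<2$,
\[
\sum_Q\rho(Q)^2\le\sum_{E\in\mathcal E}\frac{w(E)^2}{r(E)^2}\sum_{Q\subset\kappa E}r(Q)^2\le\kappa^2\sum_{E\in\mathcal E}w(E)^2\le\kappa^2S(D)^{2/p}.
\]
There are at most $\La Nn\le\La^2n^2$ children, so $\sum_Q\rho(Q)\le\La\kappa nS(D)^{1/p}$. Hence at least $n/2$ chains satisfy
\[
\sum_{Q\in\mathcal C}\rho(Q)\le2\La\kappa\,\e^{1/p}w(D).
\]
Fix such a chain and choose a hiding disc $E$ for each of its hidden members. Vitali's lemma gives a subfamily $\mathcal E'$ of the chosen discs such that the discs $\kappa E$, $E\in\mathcal E'$, are disjoint, and the discs $3\kappa E\subset\lambda E$ cover $\La Q$ for every hidden $Q\in\mathcal C$. By the claim,
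\[
\sum_{E\in\mathcal E'}w(E)\le\sum_{E\in\mathcal E'}\ \sum_{Q\in\mathcal C,\ Q\subset\kappa E}r(Q)\frac{w(E)}{r(E)}\le\sum_{Q\in\mathcal C}\rho(Q)\le2\La\kappa\,\e^{1/p}w(D).
\]
Lemma~\ref{lem:length}, applied to $\mathcal E'$ together with the visible members of $\mathcal C$, now gives \eqref{eq:visible} provided $\e$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
Put $\beta=\alpha(p-1)<2-p$. Choose $N_*>64\La^5$ so large that
\[
C_*^2\,j^2N^{p-2}\le(\La N)^{-\beta}\qquad\text{whenever }j\ge1\text{ and }N\ge2^jN_*.
\]
Suppose that Lemma~\ref{lem:A} applies to a cell $Q$, and that Lemma~\ref{lem:B} applies to the block $D$ which it selects. By (S1), the resulting child $Q'$ of $D$ then satisfies
\begin{equation}\label{eq:step}
\Theta(Q')\le(\La N(D))^{-\beta}\,\Theta(Q)\le\Theta(Q).
\end{equation}
Let $Q_0$ be the root.

\medskip\noindent
\emph{Proof of} (2). Suppose that $\phi(X)$ has zero $p$-dimensional measure. Then $X$ is covered by sets $U_i\subset X$ with $\sum(\diam\phi(U_i))^p$ as small as we please. As $X$ has no isolated points, we may assume that $\diam U_i>0$. Let $E_i$ be a disc of radius $\diam U_i$ centred in $U_i$. It is thick, and $w(E_i)\le2\eta(2)\diam\phi(U_i)$. We thus obtain a disc load which covers $X$ and for which $Q=Q_0$ satisfies
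\begin{equation}\label{eq:invariant}
x(Q)^\beta\,\Theta(Q)\le\e/C_*.
\end{equation}
If a cell $Q$ satisfies \eqref{eq:invariant}, then $k(Q)^{p-1}\Theta(Q)\le\e/C_*$ by (S3). So Lemma~\ref{lem:A} applies and selects a block with $\Theta(D)\le\e$, to which Lemma~\ref{lem:B} applies. By \eqref{eq:step} and (S3), the cell $Q'$ satisfies \eqref{eq:invariant} again.

This produces a branch whose cells $Q_n$ have bounded $\Theta(Q_n)$. They shrink to a point $z\in X$, and $z\in E_i$ for some $i$. Hence $S(Q_n)\ge m_i>0$ for all $n$, whereas $w(Q_n)\to0$ by the continuity of $\phi$. This is a contradiction.

\medskip\noindent
\emph{Proof of} (1). Suppose that $\phi(X)=\bigcup_lZ_l$, where each $Z_l$ has upper box dimension less than some fixed $s<p$. Choose finite sets $Z_{l,m}\subset Z_l$, $m\ge0$, which are $2^{-m}$-dense in $Z_l$ and satisfy $\sum_m2^{-ms}\#Z_{l,m}<\infty$. Give each point of $\phi^{-1}(Z_{l,m})$ the mass $c_l2^{-ms}$, with $c_l>0$ so small that the total mass is finite. This is a point load. Both lemmas always apply, and \eqref{eq:step} gives a branch whose cells $Q_n$ have bounded $\Theta(Q_n)$.

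Let $z$ be its limit point. Then $z\in\frac12Q_n$, so $|z-y|\le3|z-y'|$ for $y\in Q_n$ and $y'\notin Q_n$. It follows that $Q_n$ contains every $y'\in X$ with
\[
\mathrm d(\phi(z),\phi(y'))<w(Q_n)/(2\eta(3)).
\]
Choose $l$ with $\phi(z)\in Z_l$. Since $w(Q_n)\to0$, we get $S(Q_n)\ge c\,w(Q_n)^s$ for large $n$, with $c>0$ independent of $n$. Thus $\Theta(Q_n)\to\infty$, a contradiction. \qed

\section{Level Curves and Inverse Branches}\label{sec:levels}

The following local statement will provide the chains required in (S2).

\begin{prop}\label{prop:levels}
There are absolute constants $\tau\in(0,\frac12)$, $C_0\ge1$ and $N_1\ge4$ with the following property. Let $g$ be entire, $u=\log|g|$, $L\in\R$ and $N\ge N_1$. Let $a\ne b$ be points, $r=|a-b|$, and suppose that
\begin{itemize}
\item[(i)] $a$ lies in an unbounded connected set on which $u\le L$;
\item[(ii)] $u(b)=L+N$;
\item[(iii)] $u\le L+3N$ on $\Om_{1/4}(a,b)$.
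\end{itemize}
Then there is a set $F\subset[L+1,L+N-2]$, whose complement in $[L,L+N]$ has outer measure at most $N/2$, such that for every $\om\in\C$ with $\re\om\in F$ there are univalent maps
\[
\psi_1,\dots,\psi_m:\D(\om,\tau)\to\Om_{1/8}(a,b),\qquad g\circ\psi_l=\exp,\qquad1\le m\le C_0N,
\]
with pairwise disjoint images. Moreover, $c_l=\psi_l(\om)$ and $s_l=|\psi_l'(\om)|$ satisfy
\begin{equation}\label{eq:levels}
\frac1{C_0}\le\frac{s_{l+1}}{s_l}\le C_0,\qquad|c_{l+1}-c_l|\le C_0s_l,\qquad|c_m-c_1|+C_0(s_1+s_m)\ge\frac r{16}.
\end{equation}
\end{prop}

\begin{proof}
A \emph{level} is a number $y\in[L+1,L+N-2]$. For $t\le1$ put $\Delta(\om,t)=\exp\D(\om,t)$. This is a simply connected domain.

\medskip\noindent
\emph{Step 1: counting solutions.} Let $|c|\le e^{L+N-1}$. Then $|g(b)-c|\ge\frac12e^{L+N}$, while $|g-c|\le2e^{L+3N}$ on $\Om_{1/4}$. Similarly,
\[
\max_{[a,b]}|g'|\ge\frac{|g(b)-g(a)|}r\ge\frac{e^{L+N}}{2r},\qquad\sup_{\Om_{1/5}}|g'|\le\frac{20e^{L+3N}}r.
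\]
By Lemma~\ref{lem:jensen} there is an absolute constant $C_1$ such that $g'$, and $g-c$ for every such $c$, have at most $C_1N$ zeros in $\Om_{1/6}$.

\medskip\noindent
\emph{Step 2: obstructed levels.} Let $\tau\in(0,\frac12)$ be arbitrary for the moment. Call a level $y$ \emph{obstructed} if, for some $\om$ with $\re\om=y$, there is a path in $\overline{\Om}_{1/8}$ of diameter at least $r/16$ which $g$ maps into $\Delta(\om,\tau)$.

Let $y_1,\dots,y_k$ be obstructed levels at mutual distance at least $4\tau$, with corresponding points $\om_i$ and paths $\Gamma_i$. The sets
\[
V_i=\Om_{1/6}\cap g^{-1}(\Delta(\om_i,2\tau))
\]
are disjoint. A segment of length $r/32$ that starts on $\Gamma_i$ lies in $\Om_{1/6}$. Either it is contained in $V_i$, or it has an initial piece in $V_i$ along which $\log g$ varies by at least $\tau$. So the function $\tau^{-1}|g'/g|+32/r$ has integral at least $1$ over the intersection of $V_i$ with any line that meets $\Gamma_i$. In a suitable direction these lines fill a strip of width at least $r/16$. By Fubini's theorem,
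\[
\frac r{16}\le\iint_{V_i}\Big(\frac1\tau\Big|\frac{g'}g\Big|+\frac{32}r\Big).
\]
Step 1 and a change of variables give $\iint_{V_i}|g'/g|^2\le4\pi\tau^2C_1N$. The area of $\Om_{1/6}$ is less than $r^2$. Summing over $i$ and using the Cauchy--Schwarz inequality, we obtain
\[
\frac k{16}\le(4\pi C_1Nk)^{1/2}+32.
\]
Hence $k\le C_2N$, with an absolute constant $C_2$ that does not depend on $\tau$. The obstructed levels therefore have outer measure at most $8\tau C_2N$.

The levels within distance $\tau$ of $u(\zeta)$, for some critical point $\zeta\in\Om_{1/6}$ of $g$, have measure at most $2\tau C_1N$. We now fix $\tau$ so that $(8C_2+2C_1)\tau\le1/4$. A level of neither kind is called \emph{regular}.

\medskip\noindent
\emph{Step 3: inverse branches.} Let $\re\om$ be a regular level, and let $\zeta\in\overline{\Om}_{1/16}$ satisfy $g(\zeta)=e^\om$. The component of $g^{-1}(\Delta(\om,\tau))$ containing $\zeta$ lies in $\Om_{1/8}$, since a path in it from $\zeta$ to $\partial\Om_{1/8}$ would obstruct the level. So $g$ maps this component properly onto $\Delta(\om,\tau)$. It has no critical point there, and so the map is conformal. The component is thus the image of a univalent map on $\D(\om,\tau)$ which sends $\om$ to $\zeta$ and whose composition with $g$ is $\exp$.

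\medskip\noindent
\emph{Step 4: long level arcs.} Let $y$ be a regular level. The component $H$ of $\{u<y\}$ containing $a$ is unbounded by (i), and it does not contain $b$. Take $\zeta_*\in[a,b]\cap\partial H$. The set $\{u=y\}\cap\Om_{1/6}$ is a smooth one-dimensional manifold, closed in $\Om_{1/6}$.

Suppose that its component through $\zeta_*$ lies in $\Om_{1/16}$. Then it is a Jordan curve, and $u<y$ inside it by the maximum principle. As $\nabla u(\zeta_*)\ne0$, all points near $\zeta_*$ with $u<y$ are inside the curve. So $H$ is inside the curve, which is absurd. Consequently there is a simple arc $\gamma\subset\{u=y\}\cap\overline{\Om}_{1/16}$ from $\zeta_*$ to $\partial\Om_{1/16}$. Its endpoints are at least $r/16$ apart. We fix one such arc for each regular level.

A continuous branch of $\log g$ maps $\gamma$ bijectively onto a segment $T$ of the line $\re\om=y$. Let $\psi:T\to\gamma$ be the inverse map. By Step 3, near each $\om\in T$ it agrees with a univalent map $\psi_\om:\D(\om,\tau)\to\Om_{1/8}$ such that $g\circ\psi_\om=\exp$. Bieberbach's inequality gives $|\psi''/\psi'|\le4/\tau$ on $T$. With $C_3=e^{8\pi/\tau}$ it follows that
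\begin{equation}\label{eq:along}
|\psi'(\om')|\le C_3|\psi'(\om)|,\qquad|\psi(\om')-\psi(\om)|\le2\pi C_3|\psi'(\om)|
\end{equation}
for all $\om,\om'\in T$ with $|\om-\om'|\le2\pi$.

\medskip\noindent
\emph{Step 5: conclusion.} Call a regular level $y$ \emph{short} if $T$ has length less than $2\pi$. In that case \eqref{eq:along}, applied to the endpoints of $T$, gives $|\psi'(\om)|\ge r/(32\pi C_3)$ at an endpoint $\om$. By Koebe's $\frac14$-theorem, $\Om_{1/8}$ then contains a disc of radius $\tau r/(128\pi C_3)$ on which $|u-y|<\tau$. Levels at distance at least $2\tau$ give disjoint discs. Hence the outer measure of the set of short levels is bounded by an absolute constant. Let $F$ be the set of regular levels that are not short. Its complement in $[L,L+N]$ has outer measure at most $N/2$, once $N_1$ is large enough.

Let $\re\om\in F$. List the points of $(\om+2\pi i\Z)\cap T$ in their order along $T$ as $\om_1,\dots,\om_m$. Then $m\ge1$, and the endpoints of $T$ are within $2\pi$ of $\om_1$ and $\om_m$ respectively. Put $\psi_l(\xi)=\psi_{\om_l}(\xi+\om_l-\om)$. The points $c_l=\psi(\om_l)$ are distinct solutions of $g=e^\om$, so $m\le C_1N$ by Step 1. The images of the $\psi_l$ are components of $g^{-1}(\Delta(\om,\tau))$, and each contains exactly one such solution. They are therefore disjoint. Finally, \eqref{eq:levels} follows from \eqref{eq:along}, with $C_0=\max\{C_1,2\pi C_3\}$.
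\end{proof}

By Koebe's distortion theorem we can fix an absolute constant $\sg\in(0,10^{-5}\tau]$ such that every univalent map $\Psi$ on a disc $\D(\zeta,\tau)$ satisfies $|\Psi'-\Psi'(\zeta)|\le\frac12|\Psi'(\zeta)|$ on $\D(\zeta,200\sg)$. Then
\begin{equation}\label{eq:koebe}
\tfrac12|\Psi'(\zeta)|\,|\xi-\xi'|\le|\Psi(\xi)-\Psi(\xi')|\le2|\Psi'(\zeta)|\,|\xi-\xi'|,\qquad\xi,\xi'\in\D(\zeta,200\sg).
\end{equation}

\section{Growth and Paths of Successive Maxima}\label{sec:growth}

From now on
\[
g(\zeta)=f(e^\zeta),\qquad u=\log|g|,\qquad B(x)=\log M(e^x),\qquad W(x)=B(x+\sg)-B(x).
\]
The function $B$ is increasing and convex, and $B(x)/x\to\infty$. Write $B'$ for its right derivative. The function $W$ is non-decreasing and tends to infinity, and for large $x$
\begin{equation}\label{eq:convex}
x<B(x)\le2xB'(x)\le2xW(x)/\sg.
\end{equation}
The lengths of our chains will be controlled by
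\[
K(x)=3+\log_2\frac{W(x+2\sg)}{W(x)}.
\]

\subsection{The path}
Fix $x$ and put
\[
\ell_j=B(x)+(2^j-1)W(x),\qquad j\ge0.
\]
Choose $z_1$ with $\re z_1=x+\sg$ and $u(z_1)=B(x+\sg)=\ell_1$. Set $z_0=z_1-\sg$ and $r_0=\sg$. We also write $\zeta_x=z_0$, so that $\re\zeta_x=x$. Suppose that $j\ge1$ and that $z_j$ has been defined with $u(z_j)=\ell_j$. Let $r_j>0$ be the radius for which the maximum of $u$ on $\cD(z_j,r_j)$ equals $\ell_{j+1}$, and let $z_{j+1}$ be a boundary point where it is attained. Then for all $j\ge0$
\begin{equation}\label{eq:path}
|z_{j+1}-z_j|=r_j,\qquad\max_{\cD(z_j,r_j)}u=u(z_{j+1})=\ell_{j+1}.
\end{equation}
Since $u(z_j)\to\infty$, there is a least index $n\ge2$ with $|z_n-z_0|\ge3\sg$. Call $j\in\{0,\dots,n-1\}$ \emph{good} if $r_{j+1}\ge r_j/2$. Let $j_1<\dots<j_k$ be the good indices, and put $j_{k+1}=n$.

\begin{lem}\label{lem:path}
The following statements hold.
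\begin{itemize}
\item[(a)] If $j$ is good, then conditions \textup{(i)--(iii)} of Proposition~\ref{prop:levels} are satisfied with $a=z_j$, $b=z_{j+1}$, $L=\ell_j$ and $N=2^jW(x)$.
\item[(b)] For $j<n$ we have $|z_j-\zeta_x|<3\sg$ and $r_j\le96\sg$.
\item[(c)] $1\le k\le K(x)$.
\item[(d)] $|z_{j_{i+1}}-z_{j_i}|\le33r_{j_i}$ for $1\le i\le k$, and $|z_n-z_{j_1}|\ge\sg$.
\end{itemize}
\end{lem}

\begin{proof}
For any $j\ge0$ and $N=2^jW(x)$ we have $\ell_{j+1}=\ell_j+N$ and $\ell_{j+2}=\ell_j+3N$. Let $P_j$ be the union of the ray $\{z_0-t:t\ge0\}$ and the segments $[z_i,z_{i+1}]$, $i<j$. It is unbounded and connected, it contains $z_j$, and $u\le\ell_j$ on it. If $j$ is good, then
\[
\Om_{1/4}(z_j,z_{j+1})\subset\cD(z_j,r_j)\cup\cD(z_{j+1},r_{j+1}).
\]
Together with \eqref{eq:path} this proves (a).

Next we show that
\begin{equation}\label{eq:16}
r_{j+1}\le16r_j\qquad(j\ge0).
\end{equation}
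We may assume that $R=r_{j+1}-r_j>r_j$. The function $v=u-\ell_j$ is at most $3N$ on $\D(z_j,R)\subset\cD(z_{j+1},r_{j+1})$. It is non-positive on $P_j$, which meets every circle about $z_j$, and $v(z_{j+1})=N$. Lemma~\ref{lem:MS} gives $1\le\frac{12}\pi\sqrt{r_j/R}$. So $R<15r_j$, which proves \eqref{eq:16}. Since $r_j<6\sg$ for $j\le n-2$, assertion (b) follows.

If none of $0,\dots,j-1$ is good, then $|z_j-z_0|\le\sum_{i<j}2^{-i}\sg<2\sg$. Hence $k\ge1$ and $|z_n-z_{j_1}|\ge\sg$. The indices strictly between $j_i$ and $j_{i+1}$ are not good, so
\[
|z_{j_{i+1}}-z_{j_i}|\le r_{j_i}+2r_{j_i+1}\le33r_{j_i}.
\]
This proves (d). Finally, $\re z_{n-1}<x+3\sg$, and therefore
\[
(2^{n-1}-1)W(x)=u(z_{n-1})-B(x)\le B(x+3\sg)-B(x)\le3W(x+2\sg).
\]
Thus $k\le n\le K(x)$, which completes the proof of (c).
\end{proof}

\subsection{An invariant supply of good radii}
The bound for $K(x)$ that we need holds only for most $x$. When $f$ grows slowly, the levels available at the next step fill an interval that is short compared with $B(x)$, and all of them might be exceptional. The next lemma removes in advance the values of $x$ that lead to this situation. We write $|\cdot|$ for Lebesgue measure on $\R$.

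\begin{lem}\label{lem:good}
Let $q(f)<\infty$ and $\alpha>q(f)-1$. For every sufficiently large $x_*$ there is a non-empty measurable set $G\subset[x_*,\infty)$ such that each $x\in G$ satisfies $K(x)\le x^\alpha$ and
\begin{equation}\label{eq:dense}
\big|[B(x),B(x)+h]\setminus G\big|\le h/10\qquad\text{for all }h>0.
\end{equation}
\end{lem}

\begin{proof}
Note that $\alpha>0$. Choose $s\in(0,1)$ with $q(f)<1+\alpha-2s$, and let $d\mu=x^{s-1}dx$ on $(0,\infty)$. By \eqref{eq:q}, for large $t$,
\[
\int_t^{2t}(K(x)-3)\,dx\le2\sg\log_2W(2t+2\sg)=O(t^{1+\alpha-2s}).
\]
The integrand is non-negative. So the set of $x\in[t,2t]$ with $K(x)>x^\alpha$ has length $O(t^{1-2s})$ and $\mu$-measure $O(t^{-s})$. Consequently
\[
E_0=\{x\ge x_*:K(x)>x^\alpha\}
\]
has finite $\mu$-measure.

For a measurable set $E\subset(0,\infty)$ consider the open set
\[
E^*=\{y>0:|E\cap[y,y+h]|>h/10\text{ for some }h>0\}.
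\]
Each of its points lies in a bounded open interval $I\subset(0,\infty)$ with $|E\cap I|>|I|/10$. If $t$ is the right endpoint of $I$, then
\[
\mu(I)\le s^{-1}t^{s-1}|I|\le10s^{-1}\mu(E\cap I).
\]
A compact subset of $E^*$ is covered by finitely many such intervals, with multiplicity at most two. Hence $\mu(E^*)\le20s^{-1}\mu(E)$.

By \eqref{eq:convex}, if $x_*$ is large, then
\[
B(x)^{s-1}B'(x)\ge\tfrac12(B(x)/x)^s\,x^{s-1}\ge40s^{-1}x^{s-1}\qquad(x\ge x_*).
\]
A change of variables now gives
\begin{equation}\label{eq:contract}
\mu\{x\ge x_*:B(x)\in E^*\}\le\frac s{40}\,\mu(E^*)\le\frac12\mu(E).
\end{equation}
Define an increasing sequence of sets by
\[
E_{m+1}=E_0\cup\{x\ge x_*:B(x)\in E_m^*\}.
\]
By \eqref{eq:contract} and induction, $\mu(E_m)\le2\mu(E_0)$ for all $m$. Since $\mu([x_*,\infty))=\infty$, the set $G=[x_*,\infty)\setminus\bigcup_mE_m$ is not empty. If $x\in G$, then $K(x)\le x^\alpha$, $B(x)>x_*$, and $|E_m\cap[B(x),B(x)+h]|\le h/10$ for all $m$ and $h$. Letting $m\to\infty$ gives \eqref{eq:dense}.
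\end{proof}

\section{Conformal Dimension of Julia Sets and Escaping Sets}\label{sec:main}

\subsection{The system of an entire function}
Let $x_*\ge1$ be so large that \eqref{eq:convex} holds for $x\ge x_*$ and $W(x_*)\ge N_1$. Let $G\subset[x_*,\infty)$ be a non-empty measurable set all of whose points satisfy \eqref{eq:dense}. For instance, $G=[x_*,\infty)$ is allowed.

\begin{dfn}[\emph{Chart}]
A \emph{chart} is a triple $(\nu,x,\Psi)$, where $\nu\ge0$ is an integer, $x\in G$, and $\Psi$ is a univalent map on $\D(\zeta_x,\tau)$ with $f^\nu\circ\Psi=\exp$. Its \emph{cell} is
\[
Q=\cD\big(\Psi(\zeta_x),\tfrac\tau{20}|\Psi'(\zeta_x)|\big),\qquad\text{with }x(Q)=x.
\]
\end{dfn}

By Koebe's $\frac14$-theorem, $3Q$ lies in the image of $\Psi$, and $Q\subset\Psi(\D(\zeta_x,\tau/4))$.

\begin{prop}\label{prop:system}
There is an absolute constant $\La$ such that the cell of any chart is the root of a $(\La,W(x_*)/2)$-system with the following properties.
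\begin{itemize}
\item[(a)] If $K(x)\le x^\alpha$ for all $x\in G$, then the system has exponent $\alpha$.
\item[(b)] The limit set $X$ lies in $A(f)$.
\item[(c)] If $f$ has no multiply connected Fatou component, then $X\subset J(f)$.
\end{itemize}
\end{prop}

\begin{proof}
Every cell of the system will be the cell of a chart. Let $(\nu,x,\Psi)$ be a chart with cell $Q$, and put $\delta=|\Psi'(\zeta_x)|$. We define the children and grandchildren of $Q$, using the notation of Lemma~\ref{lem:path}. By part (b) of that lemma, the points $z_0,\dots,z_n$ and the sets $\Om_{1/8}(z_j,z_{j+1})$, $j<n$, lie in $\D(\zeta_x,200\sg)$, where \eqref{eq:koebe} applies.

\medskip\noindent
\emph{The blocks.} For $1\le i\le k$ put
\[
D_i=\cD(\Psi(z_{j_i}),8\delta r_{j_i}),\qquad N(D_i)=2^{j_i}W(x)\ge2^iW(x_*)/2.
\]
Then $D_i\subset\cD(\Psi(\zeta_x),774\sg\delta)\subset\frac12Q$. By Lemma~\ref{lem:path}(d), the disc $9D_i$ contains $\Psi(z_{j_{i+1}})$. In particular, $\bigcup9D_i$ contains $\Psi(z_{j_1})$ and $\Psi(z_n)$, which are at least $\sg\delta/2=10\sg r(Q)/\tau$ apart. So (S1) holds if $\La$ is large enough.

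\medskip\noindent
\emph{The cells.} Fix $i$ and write $D=D_i$, $j=j_i$ and $N=N(D)$. Let $F$ be the set given by Proposition~\ref{prop:levels} and Lemma~\ref{lem:path}(a). Since
\[
[\ell_j,\ell_j+N]\subset[B(x),B(x)+2N],
\]
it follows from \eqref{eq:dense} that the complement of $F\cap G$ in $[\ell_j,\ell_j+N]$ has outer measure at most $N/2+N/5$. We can therefore choose at least $N/10$ numbers $y\in F\cap G$ at mutual distance at least $1$.

For each of them apply Proposition~\ref{prop:levels} with $\om=\zeta_y$. The resulting maps $\psi_1,\dots,\psi_m$ satisfy
\[
f^{\nu+1}\circ\Psi\circ\psi_l=g\circ\psi_l=\exp,
\]
so the triples $(\nu+1,y,\Psi\circ\psi_l)$ are charts. Their cells $Q_1,\dots,Q_m$, taken for all the chosen $y$, are the children of $D$.

The images of all these charts lie in $\Psi(\Om_{1/8}(z_j,z_{j+1}))\subset\frac12D$. They are pairwise disjoint. For equal $y$ this is part of Proposition~\ref{prop:levels}, and for different $y$ it holds because $|u-y|<\tau<\frac12$ on the image of $\psi_l$. Hence the tripled children of $D$ are disjoint. The cell $Q_l$ has centre $\Psi(c_l)$, and
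\[
\tau\delta s_l/40\le r(Q_l)\le\tau\delta s_l/10.
\]
By \eqref{eq:levels} and \eqref{eq:koebe}, consecutive radii differ by a factor of at most $4C_0$, and the centre of $Q_{l+1}$ lies in $(80C_0/\tau)Q_l$. Also, one of the numbers $|c_m-c_1|$, $C_0s_1$, $C_0s_m$ is at least $r_j/48$. So $\diam\bigcup Q_l$ is at least an absolute constant times $\delta r_j=r(D)/8$. As $m\le C_0N$, condition (S2) holds for a large absolute $\La$.

Repeating the construction for each new chart, we obtain the system. By \eqref{eq:convex}, the chosen numbers $y$ satisfy
\begin{equation}\label{eq:labels}
B(x)+1\le y\le B(x)+2N\le(2/\sg+2)Nx.
\end{equation}
Together with Lemma~\ref{lem:path}(c) this proves (a), provided $\La\ge2/\sg+2$.

\medskip\noindent
\emph{The limit set.} Let $z\in X$. Let $(\nu_0+t,x_t,\Psi_t)$, $t\ge0$, be the charts along a branch that shrinks to $z$, and let $Q^t$ be their cells. Then $z=\Psi_t(\xi_t)$ with $\xi_t\in\D(\zeta_{x_t},\tau/4)$, and $f^{\nu_0+t}(z)=e^{\xi_t}$. By \eqref{eq:labels}, $\re\xi_t\ge B^t(x_0)$ for $t\ge1$. This means that $|f^{\nu_0+t}(z)|\ge M^t(e^{x_0})$, which proves (b).

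By Koebe's distortion theorem, $|\Psi_t'(\xi_t)|\le60r(Q^t)/\tau\to0$. Differentiating the identity $f^{\nu_0+t}\circ\Psi_t=\exp$, we find that
\begin{equation}\label{eq:expand}
|(f^\nu)'(z)|/|f^\nu(z)|\to\infty\qquad(\nu\to\infty).
\end{equation}
Suppose that all Fatou components are simply connected and that a disc $\D(z,\varrho)$ lies in the Fatou set. Fix $z_*\in J(f)$. Each $f^\nu$ maps this disc into a simply connected domain that omits $z_*$. The Schwarz lemma and Koebe's $\frac14$-theorem give $\varrho|(f^\nu)'(z)|\le4|f^\nu(z)-z_*|$. Since $f^\nu(z)\to\infty$, this contradicts \eqref{eq:expand}, and (c) follows.
\end{proof}

\begin{lem}\label{lem:local}
If $W(x_*)>128\La^5$, then every open set $U$ that meets $J(f)$ contains the image of a chart.
\end{lem}

\begin{proof}
Take $x\in G$ and the system of the chart $(0,x,\exp)$. Its limit set $X$ is uncountable by Lemma~\ref{lem:thick}. By Montel's theorem $\bigcup_mf^m(U)$ omits at most one point of $\C$, and the iterates of $f$ have only countably many critical values. So there are $z\in X$, $m\ge0$ and a univalent branch $h$ of $f^{-m}$ that maps a neighbourhood of $z$ into $U$. Along a branch of the tree that shrinks to $z$, the image of each chart lies in the preceding cell. Hence some chart $(\nu,y,\Psi)$ has its image in the domain of $h$, and $(\nu+m,y,h\circ\Psi)$ is the required chart.
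\end{proof}

\subsection{The main results}

\begin{thm}\label{thm:main}
Let $f$ be a transcendental entire function with $q(f)<\infty$, and let $U\subset\C$ be an open set that meets $J(f)$. Then
\[
\Cdim_H(A(f)\cap U)\ge1+\frac1{q(f)}.
\]
If $f$ has no multiply connected Fatou component, then the same bound holds for $A(f)\cap J(f)\cap U$.
\end{thm}

\begin{proof}
Let $Y$ be the set in question, let $\phi$ be an $\eta$-quasisymmetric map on $Y$, and let $1<p<1+1/q(f)$. The last inequality says that $(q(f)-1)(p-1)<2-p$. So there is $\alpha>q(f)-1$ with $\alpha(p-1)<2-p$. Take $\La$ from Proposition~\ref{prop:system} and $N_*>64\La^5$ from Theorem~\ref{thm:criterion}. Choose $x_*$ so large that, in addition to the earlier requirements, $W(x_*)\ge2N_*$ and Lemma~\ref{lem:good} applies. Let $G$ be the set given by that lemma.

Lemma~\ref{lem:local} and Proposition~\ref{prop:system} provide a $(\La,W(x_*)/2)$-system of exponent $\alpha$ whose limit set $X$ lies in $Y$. By Theorem~\ref{thm:criterion}(2), $\dim_H\phi(Y)\ge\dim_H\phi(X)\ge p$. It remains to let $p$ increase to $1+1/q(f)$.
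\end{proof}

\begin{thm}\label{thm:packing}
Let $f$ be any transcendental entire function, and let $U\subset\C$ be an open set that meets $J(f)$. Then $\Cdim_P(A(f)\cap U)=2$. If $f$ has no multiply connected Fatou component, then $\Cdim_P(A(f)\cap J(f)\cap U)=2$.
\end{thm}

\begin{proof}
Let $Y$ be the set in question, $\phi$ an $\eta$-quasisymmetric map on $Y$, and $p\in(1,2)$. Take $N_*$ from Theorem~\ref{thm:criterion} with $\alpha=0$. Choose $x_*$ large, with $W(x_*)\ge2N_*$, and put $G=[x_*,\infty)$. As before we obtain a system whose limit set lies in $Y$. Part (1) of Theorem~\ref{thm:criterion} does not require (S3), and it gives $\dim_P\phi(Y)\ge p$. Hence $\Cdim_PY\ge2$. The identity map gives the opposite inequality.
\end{proof}

Since $A(f)\subset I(f)$, the case $q(f)=1$ of Theorem~\ref{thm:main} has the following consequence.

\begin{cor}\label{cor:finite}
If $f$ is a transcendental entire function of finite order, then $\Cdim_HI(f)=2$. If, moreover, $f$ has no multiply connected Fatou component, then $\Cdim_HJ(f)=2$.
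\end{cor}

We end by showing that Theorem~\ref{thm:main} is sharp for every value of $q(f)$.

\begin{cor}\label{cor:minimal}
For every $d\in(1,2]$ there is $f\in\mathcal B$ such that
\[
\Cdim_H(I(f)\cap U)=\Cdim_H(J(f)\cap U)=\dim_HJ(f)=1+\frac1{q(f)}=d
\]
for every open set $U$ that meets $J(f)$. In particular, $J(f)$ is minimal for conformal dimension. Non-empty relatively open pieces of Julia sets with different values of $d$ are never quasisymmetrically equivalent.
\end{cor}

\begin{proof}
For $1<d<2$, Stallard \cite{St} constructed a function $f\in\mathcal B$ with $\dim_HJ(f)=d$ and $q(f)\le1/(d-1)$. These properties are also recorded in \cite[Section 4]{ReS}. For $d=2$ take $f(z)=\lambda e^z$ with any $\lambda\ne0$. In both cases $A(f)\subset I(f)\subset J(f)$, and Theorem~\ref{thm:main} gives
\[
d\le1+\frac1{q(f)}\le\Cdim_H(I(f)\cap U)\le\Cdim_H(J(f)\cap U)\le\dim_HJ(f)\le d.\qedhere
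\]
\end{proof}

\begin{rem}
In the statements about $J(f)$, the assumption on the Fatou components cannot be omitted. Bishop \cite{Bi} constructed transcendental entire functions, of arbitrarily slow growth and with multiply connected Fatou components, whose Julia sets have Hausdorff and packing dimension one.
\end{rem}

\end{document}
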